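\documentclass[11pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\E}[1]{\mathbf{E}\left[#1\right]}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\eps}{\varepsilon}
\newcommand{\Solve}{\mathrm{Solve}}
\newcommand{\Crude}{\mathrm{Crude}}

\title{Randomized Iterative Methods for Linear Systems\\ with Subpolynomial Dependence on the Condition Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Randomized Kaczmarz and sketch-and-project methods solve a linear system in $n$ unknowns from a stream of independent random equations while storing only a few vectors. The number of equations they use grows polynomially with the condition number $\kappa$, even with acceleration. Sharan, Sidford and Valiant conjectured that such growth is unavoidable for every algorithm with $o(n^2)$ bits of memory. We \emph{disprove this conjecture}. For each $1\le r\le n$ we give a method which stores $O(n^2\ell^{3/2}/r)$ bits, where $\ell$ is a logarithmic word length, and whose sample complexity depends on $\kappa$ only through $\ell$ and the factor $\exp(O(\sqrt{\log\kappa\,\log(r\ell)}))$. No gaps or clusters in the spectrum are assumed. For Gaussian equations with polynomially bounded $\kappa$, it needs $n^{1+o(1)}$ equations and $o(n^2)$ bits. With \emph{nearly linear memory} and polynomial time per equation, it replaces $\sqrt\kappa$ by $\kappa^{\alpha}$ for any fixed $\alpha>0$, at the price of a factor polynomial in $n$ and $\ell$. The main idea is to use the stream as a noisy memory from which a preconditioner, too large to store, can be read back exactly.
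\end{abstract}

\section{Introduction}

Many linear systems in statistics, imaging and machine learning are never held in memory. Their equations arrive at random, are used once, and are discarded. Randomized iterative methods suit this setting, since they keep little more than the current iterate.

Gower and Richt\'arik \cite{GR} placed a large family of such methods in one framework. To solve a consistent system $Ax=b$ with $A\in\R^{m\times n}$, their sketch-and-project method draws an independent random matrix $S$ at each step and projects the iterate onto the solutions of $S^TAx=S^Tb$. In Euclidean geometry the step is
\begin{equation}\label{eq:sap}
x\leftarrow x-(Zx-z),\qquad Z=A^TS(S^TAA^TS)^\dagger S^TA,\qquad z=A^TS(S^TAA^TS)^\dagger S^Tb .
\end{equation}
The mean squared error contracts at the rate $\rho=1-\lambda_{\min}(\E{Z})$. Ill-conditioned systems therefore need very many steps, and the authors close their paper by calling for preconditioning strategies.

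A general preconditioner, however, has about $n^2$ entries. With that much memory one could store $n$ independent equations and eliminate. This leads to a basic question:
\begin{quote}
\emph{Must a method that cannot store an $n\times n$ matrix pay polynomially for the condition number?}
\end{quote}
Sharan, Sidford and Valiant \cite{SSV} conjectured that it must. In their formulation the coefficient vectors are Gaussian, and their covariance has condition number $\kappa$, polynomially bounded in $n$. The conjecture is that, for a suitable distribution over covariances, recovering a unit solution vector to small constant error takes either order $n^2$ bits of memory or $n\cdot\mathrm{poly}(\kappa)$ equations. We show that the answer is no.

\subsection{Contributions}

Let $\ell$ denote the logarithm of the problem parameters, defined in \eqref{eq:ell}. The notation $\tilde O$ hides powers of $\ell$.

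\textbf{1. New method.} We give a method which uses the data only through averages of sketch-and-project steps. An integer $r\in[1,n]$ sets the factor by which its memory falls below $n^2$. Theorem~\ref{thm:main} bounds its memory, counted in bits, and its sample complexity. Table~\ref{tab:main} summarizes the Gaussian case.

\textbf{2. The conjecture is false.} For Gaussian equations with $\kappa\le n^{a}$, where $a$ is any constant, $o(n^2)$ bits and $n^{1+o(1)}$ equations suffice (Corollary~\ref{cor:gauss}). Even with unlimited memory, $\Omega(n)$ equations are needed.

\textbf{3. Nearly linear memory.} With $r=n$ the method stores $\tilde O(n)$ bits and spends polynomial time per sample. The dependence on $1/(1-\rho)$ is linear for \eqref{eq:sap} and a square root for its accelerated version. Here it is an arbitrarily small power, at the price of a factor polynomial in $n$ and $\ell$ (Corollary~\ref{cor:sap}). To our knowledge, no such bound was known for general spectra with subquadratic memory.

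\textbf{4. Noisy equations.} For least squares the same method has the optimal statistical error, up to a constant factor, after a burn-in that is subpolynomial in $\kappa$.

\textbf{5. Limitations.} These are complexity results, and the constants are large. For $r<n$ one decoding step is an exhaustive search. This is allowed in the model of \cite{SSV}, which restricts only memory and samples. We do not prove a matching lower bound.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l|c|c|}
\hline
Method & Memory (bits) & Equations\\ \hline
Kaczmarz, stochastic gradient \cite{SV,GR} & $\tilde O(n)$ & $\tilde O(n\kappa)$\\
Accelerated variants \cite{Jain,GHRS} & $\tilde O(n)$ & $\tilde O(n\sqrt\kappa)$\\
Store and eliminate & $\tilde O(n^2)$ & $O(n)$\\
Theorem~\ref{thm:main} & $\tilde O(n^2/r)$ & $n\,(r\ell)^{O(1)}\,2^{O(\sqrt{\log\kappa\,\log(r\ell)})}$\\ \hline
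\end{tabular}
\caption{Solving a consistent system from Gaussian equations whose covariance has condition number $\kappa$.}
\label{tab:main}
\end{table}

\subsection{Background and Related Work}

Strohmer and Vershynin \cite{SV} proved linear convergence of the randomized Kaczmarz method. Momentum reduces the dependence on the condition number to a square root \cite{LW,GHRS,Jain}. A square root is also necessary for methods that use matrix--vector products, when the dimension is large enough \cite{DEM}. There is no conflict with our result, because our method makes more than $n$ such products in total.

Raz \cite{Raz} showed that random equations over $\mathbb F_2$ require either quadratic memory or exponentially many samples. Over the reals, \cite{SSV} proved that subquadratic memory forces a dependence on the accuracy for isotropic Gaussian equations. Trade-offs between memory and queries are also known for nonsmooth convex optimization and feasibility problems \cite{Marsden,Blanchard}.

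The closest positive result is due to Kelner, Marsden, Sharan, Sidford, Valiant and Yuan \cite{BSLS}. With nearly linear memory they obtain polylogarithmic dependence on $\kappa$ when the spectrum lies in a fixed number of well-conditioned clusters. Their bound grows exponentially with the number of clusters and gives no such gain for a spectrum that fills its range. Our recursion over scales is similar to theirs and to the regularized preconditioning chains of Derezi\'nski and Sidford \cite{DS}. The difference is that we cross an arbitrary band of the spectrum with a number of recursive calls that is only polylogarithmic in the band's condition number.

To do so we borrow several ideas. Rounding with a random shift to make recomputation consistent, and balancing the depth of a recursion against its precision, come from Saks and Zhou \cite{SZ}. Recovering a string from a noisy copy and a short checksum is Slepian--Wolf coding \cite{SW}, known in cryptography as a secure sketch \cite{DORS}. Our exact solver is a block form of Dixon's $p$-adic lifting \cite{Dixon}, with random block projections in the spirit of \cite{Cop,EGGSV}.

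Liu, Nguyen and Yang \cite{LNY} solve explicitly given integer systems in nearly linear space and polynomial time. Kelner \cite{Kelner} solves them in $\tilde O(n\cdot\mathrm{nnz}(A))$ bit operations. The latter bound suggested to us making the matrix congruent to the identity, so that a lifting step costs one product, and we claim no novelty for that device. Both results concern a matrix that is given exactly. In our setting, estimating the matrix accurately enough to apply them would itself take $\mathrm{poly}(\kappa)$ samples.

\section{One Method in Three Layers}\label{sec:method}

Logarithms are to base two. We write $\norm{X}$ for the spectral norm, $|X|$ for the largest absolute value of an entry, and $\norm{X}_H=\norm{H^{1/2}X}$ for positive definite $H$. Constants in $O(\cdot)$ are absolute.

\subsection{The Stream}

The algorithm receives independent copies of a pair $(Z,z)$, where $Z\in\R^{n\times n}$ is symmetric positive semidefinite and $z\in\R^n$. It sees one pair at a time and cannot return to it. Its \emph{memory} is the number of bits it carries from one pair to the next, including any random bits it wishes to reuse. Let $\Sigma=\E{Z}$, and let $x^*$ solve $\Sigma x^*=\E{z}$.

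\begin{assumption}\label{ass}
The algorithm knows numbers $\kappa,\nu\ge1$ and $\sigma\ge0$ such that:
\begin{enumerate}
\item[(i)] $\kappa^{-1}I\preceq\Sigma\preceq I$ and $\norm{x^*}\le1$;
\item[(ii)] the average $\hat\Sigma$ of any $N\ge\nu$ copies of $Z$ satisfies $\E{\norm{\Sigma^{-1/2}\hat\Sigma\Sigma^{-1/2}-I}^2}\le\nu/N$;
\item[(iii)] $\E{\norm{z-Zx^*}_{\Sigma^{-1}}^2}\le\sigma^2$.
\end{enumerate}
\end{assumption}

Consistent systems have $\sigma=0$. The number $\nu$ is the sample size from which a method with unlimited memory could build a preconditioner. Linear dependence on $\nu$ cannot be avoided, as the scalar example in which $Z=1$ with probability $1/\nu$ and $Z=0$ otherwise shows. For an accuracy $\eps\in(0,1)$, put
\begin{equation}\label{eq:ell}
\ell=\lceil\log(4n\nu\kappa(1+\sigma)/\eps)\rceil .
\end{equation}

\begin{theorem}[Main result]\label{thm:main}
Let Assumption~\ref{ass} hold and let $1\le r\le n$ be an integer. The method below uses $O(n^2\ell^{3/2}/r)$ bits of memory and at most
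\[
\nu\,(r\ell)^{O(1)}\,2^{O(\sqrt{\log\kappa\,\log(r\ell)})}+O(\sigma^2/\eps^2)
\]
samples. With probability at least $9/10$ it returns $x$ with $\norm{x-x^*}_\Sigma\le\eps$. For $r=n$, the computation between samples takes time polynomial in $n$ and $\ell$ and stays within the same space bound.
\end{theorem}

Accuracy $\eps$ in the Euclidean norm follows on replacing $\eps$ by $\eps/\sqrt\kappa$.

\subsection{Three Layers}

Let $w=\lceil n/r\rceil$, and call an $n\times w$ matrix a \emph{block}. Split $\{1,\dots,n\}$ into at most $r$ \emph{parts} of size at most $w$. For a part $J$, let $I_J$ be the block formed by the columns of $I$ indexed by $J$, padded with zero columns. Vectors are padded to blocks in the same way. Set
\begin{equation}\label{eq:params}
\Gamma=2^{\lceil10+\sqrt{\log\kappa\,\log(r\ell)}\rceil},\qquad
L=\left\lceil\frac{\log(8\kappa)}{\log\Gamma}\right\rceil,\qquad
\delta=2^{-16}\,\Gamma^{-2}r^{-3}\ell^{-2}.
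\end{equation}
Then
\begin{equation}\label{eq:L}
1\le L\le2+\sqrt{\log\kappa/\log(r\ell)}\le2+\sqrt\ell\le2\ell .
\end{equation}
We use the regularized matrices $H_j=\Sigma+\lambda_jI$, where $\lambda_j=\Gamma^{-j}$ and $0\le j\le L$. Consecutive ones are linked by
\begin{equation}\label{eq:G}
G_j=H_j^{-1}H_{j+1}=I-\gamma_jH_j^{-1},\qquad\gamma_j=\lambda_j-\lambda_{j+1},\qquad\Gamma^{-1}I\preceq G_j\preceq I .
\end{equation}
For each $j$ we build two procedures, $\Solve_j$ and $\Crude_j$. Both take a block $R$ and approximate $H_j^{-1}R$. A call with output $X$ has \emph{accuracy} $\eta$ if
\[
\norm{X-H_j^{-1}R}_{H_j}\le\eta\norm{R}_{H_j^{-1}} .
\]
We will show that $\Crude_j$ has accuracy $1/3$ and $\Solve_j$ has accuracy $\delta$.

\paragraph{1. Refine.} A \emph{batch} consists of $N$ fresh samples, with $N$ fixed in Section~\ref{sec:proof}. If $\hat\Sigma$ is the average of their matrices $Z$, then $\hat\Sigma X$ can be accumulated without forming $\hat\Sigma$. The procedure $\Solve_j(R)$ starts from $X=0$ and repeats the step
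\begin{equation}\label{eq:refine}
\boxed{\quad X\leftarrow X+\Crude_j\big(R-\hat\Sigma X-\lambda_jX\big)\quad}
\end{equation}
$\lceil\log(2/\delta)\rceil$ times, each time with a new batch. At the first level, $\Crude_0(R)=\frac23R$.

\paragraph{2. Freeze.} The block $I_J-\gamma_j\Solve_j(I_J)$ approximates $G_jI_J$. We call any block within $\delta$ of $G_jI_J$ in spectral norm a \emph{reading} of part $J$. Different calls give different readings, and we now make them consistent.

Let $h$ be the largest power of two not exceeding $\Gamma^{-2}/(18\sqrt{n\ell})$. Draw independent uniform shifts $u_0,\dots,u_{n-1}\in[0,1)$, afresh for each level. Take one reading of each part, and let $Y\in\R^{n\times n}$ be the matrix they form. Define
\begin{equation}\label{eq:freeze}
\boxed{\quad K_{ab}=\big\lfloor Y_{ab}/h+u_{(a-b)\bmod n}\big\rfloor,\qquad M_j=I+2K\quad}
\end{equation}
We store neither $Y$ nor $K$. Fix a prime $q>\max\{nw,6/h\}$ with $O(\ell)$ bits. For each part, list the entries in those columns of $K$ as $k_1,k_2,\dots$, and store only the checksums
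\begin{equation}\label{eq:check}
\sum_i k_i\,i^{\,t}\bmod q,\qquad0\le t<4w^2 .
\end{equation}
The shifts and checksums form the \emph{record} of level $j$. Lemma~\ref{lem:freeze} shows that $\tilde G_j=\frac h2M_j$ is close to $G_j$, and that $M_jI_J$ can be recovered exactly from the record and any later reading. Hence an exact product $M_jX=\sum_J(M_jI_J)(I_J^TX)$ costs at most $r$ calls to $\Solve_j$.

\paragraph{3. Lift.} Exact products allow exact algebra. Lemma~\ref{lem:lift} applies $M_j^{-1}$ to a block using $O(r^2\ell)$ of them, however badly conditioned $G_j$ is. The procedure $\Crude_{j+1}(R)$ computes
\begin{equation}\label{eq:crude}
\boxed{\quad Y_1=\Solve_j(R),\qquad Y_2=\tilde G_j^{-1}Y_1,\qquad X=\Solve_j(R+\gamma_jY_2)\quad}
\end{equation}
and returns $X$. Already $Y_2$ approximates $H_{j+1}^{-1}R$ in the spectral norm. The last call converts this into accuracy in the $H_{j+1}$-norm.

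\paragraph{The complete method.} Build the records of levels $0,\dots,L-1$ in this order. Then start from $x=0$ and perform $\ell$ steps
\begin{equation}\label{eq:outer}
\boxed{\quad x\leftarrow x+\Solve_L\big(\hat z-\hat\Sigma x\big)\quad}
\end{equation}
where $(\hat\Sigma,\hat z)$ is an average of fresh samples. In the step that is followed by $i$ further steps, use $N+\lceil2^{-i}N'\rceil$ samples, where $N'=(320\sigma/\eps)^2$. We count these averages as batches too.

The reason for the gain is as follows. Refinement restores the accuracy $\delta$ at every level, so the factor $\delta^{-2}\approx\Gamma^4$ in the batch size is paid only once. Each level multiplies the number of batches by $(r\ell)^{O(1)}$. The total overhead is about $\Gamma^4(r\ell)^{O(\log\kappa/\log\Gamma)}$, and \eqref{eq:params} balances the two factors.

\subsection{Arithmetic}\label{sec:arith}

Let $p=c\ell$ for a large absolute constant $c$. On input zero, $\Solve_j$ and $\Crude_j$ return zero. Otherwise they scale $R$ by a power of two so that $1\le|R|<2$, work in fixed point with $p$ bits on each side of the binary point, and undo the scaling on return. Shifts and readings are multiples of $2^{-p}$. Batch sums are accumulated from rounded terms, modulo a power of two large enough for the final sum. The method aborts if a number overflows or a decoding step has no solution, so its resource bounds always hold.

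All blocks in the analysis of Section~\ref{sec:proof}, and all matrices applied to them, have norm $2^{O(\ell)}$ with a constant independent of $c$. A rounding changes a block by at most $n2^{-p}$, while $\norm{R}_{H_j^{-1}}\ge1/2$ after scaling. For large $c$, rounding therefore adds at most $\delta^2\norm{R}_{H_j^{-1}}$ to each error estimate for a step of \eqref{eq:refine} or \eqref{eq:crude}. It adds at most $\delta^2$ to the error of a reading and at most $\eps/10$ to the error in a step of \eqref{eq:outer}. We carry these terms explicitly.

\section{Special Cases: Examples}

\subsection{Sketch-and-Project}

Take $(Z,z)$ from \eqref{eq:sap}, with $\E{Z}$ positive definite. Then $\sigma=0$, and we may take $\kappa=1/(1-\rho)$. The other geometries of \cite{GR} reduce to this one by a change of variables.

Let $\nu_2$ be the least number with $\E{Z\Sigma^{-1}Z}\preceq\nu_2\Sigma$. The accelerated method of \cite{GHRS} takes $\tilde O(\sqrt{\nu_2/(1-\rho)})$ steps. Bounding the spectral norm by the Frobenius norm shows that Assumption~\ref{ass}(ii) holds with $\nu=n\nu_2$.

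\begin{corollary}\label{cor:sap}
Let $\norm{x^*}\le1$ and $\alpha\in(0,1)$. With probability at least $9/10$, the system can be solved to accuracy $\eps$ from
\[
\nu_2\,(n\ell)^{O(1/\alpha)}\,(1-\rho)^{-\alpha}
\]
independent sketches, using $O(n\ell^{3/2})$ bits of memory and polynomial time per sketch.
\end{corollary}
\begin{proof}
Take $r=n$ in Theorem~\ref{thm:main} and use $C\sqrt{st}\le\alpha s+C^2t/(4\alpha)$.
\end{proof}

\subsection{Randomized Kaczmarz}

If $S$ selects one row $a^T$ of $A$, then $Z=aa^T/\norm{a}^2$. Suppose that $Z\preceq\tau\Sigma$ for every row, which is a bound on the leverage of the rows. The matrix Bernstein inequality \cite{Tropp} gives $\nu=O(\tau\log(2n))$. The number of rows plays no further role and may be infinite.

\subsection{Gaussian Kaczmarz}

If $S$ is a standard Gaussian vector, the sketched equation has coefficient vector $a=A^TS\sim N(0,A^TA)$. This is the model of \cite{SSV}. Here we take $Z=aa^T$ and $z=ya$, where $y$ is the right-hand side of the equation. Standard bounds for sample covariance matrices \cite[Section~4.6]{Ver} give $\nu=O(n)$.

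\begin{corollary}[Disproof of the conjecture]\label{cor:gauss}
Fix $a_0>0$ and $\eps\in(0,1)$. Let $a\sim N(0,\Sigma)$, where $\Sigma$ is unknown and $n^{-a_0}I\preceq\Sigma\preceq I$. Let $y=a^Tx^*$ with $\norm{x^*}\le1$. For large $n$, a vector with $\norm{x-x^*}\le\eps$ can be found with probability at least $9/10$ using either of the following:
\begin{enumerate}
\item[(i)] $O(n^2/\log^{3/2}n)$ bits and $n\,2^{O(\sqrt{\log n\,\log\log n})}=n^{1+o(1)}$ equations, with constants depending on $a_0$;
\item[(ii)] $\tilde O(n^{2-\alpha})$ bits and $n^{1+O(\alpha+\sqrt{a_0\alpha})}$ equations, for any fixed $\alpha\in(0,1]$.
\end{enumerate}
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} with $\kappa=n^{a_0}$ and accuracy $\eps/\sqrt\kappa$, so that $\ell$ is of order $\log n$. Take $r=\lceil\log^3n\rceil$ for (i) and $r=\lceil n^\alpha\rceil$ for (ii).
\end{proof}

Part (i) excludes a lower bound of $n\kappa^{c'}$ equations at $\kappa=n^{a_0}$ for every $c'>0$, even if $c'$ is allowed to depend on $a_0$.

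\subsection{Gaussian Least Squares}

Now let $y=a^Tx^*+e$, where $e$ is independent of $a$ and has mean zero and variance $s^2$. Then $\sigma^2=ns^2$. The second term in Theorem~\ref{thm:main} becomes $O(ns^2/\eps^2)$, which is the usual statistical cost of least squares. In particular, Corollary~\ref{cor:gauss} remains true when $s\le n^{-a_0/2}$.

\section{Exact Algebra from Inexact Products}

In this section we fix a level and drop the index $j$.

\subsection{Recovering the Frozen Matrix}

\begin{lemma}\label{lem:freeze}
Fix the readings that form $Y$. The record has $O(nw\ell)$ bits. With probability at least $1-1/(80\ell)$ over the shifts, both of the following hold:
\begin{enumerate}
\item[(i)] $\norm{\frac h2M-G}\le\Gamma^{-2}$;
\item[(ii)] for every part $J$, the block $MI_J$ can be computed from the record and any reading of $J$, in polynomial time and $O(nw\ell)$ bits of space.
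\end{enumerate}
\end{lemma}

\begin{proof}
The record consists of $n$ shifts and at most $4rw^2\le8nw$ checksums, each of $O(\ell)$ bits.

(i) Write $K-Y/h=\sum_{t=0}^{n-1}E_t$, where $E_t$ contains the entries with $a-b\equiv t\pmod n$. The matrix $E_t$ depends only on $u_t$. It has mean zero, because $\E{\lfloor y+u_t\rfloor}=y$ whenever $y$ is a multiple of $2^{-p}$. It has at most one nonzero entry in each row and column, so $\norm{E_t}\le1$.

The matrix Hoeffding inequality \cite[Theorem~1.3]{Tropp}, applied to the symmetric dilations, states that $\norm{\sum_tE_t}\ge s$ with probability at most $2ne^{-s^2/(8n)}$. For $s=8\sqrt{n\ell}$ this is at most $1/(160\ell)$. Outside this event, since $\norm{Y-G}\le\sqrt r\,\delta$,
\[
\norm{\tfrac h2M-G}\le\tfrac h2+8h\sqrt{n\ell}+\sqrt r\,\delta\le\Gamma^{-2}.
\]

(ii) Let $\theta=1/(480r^2\ell)$. Call an entry \emph{fragile} if $Y_{ab}/h+u_{(a-b)\bmod n}$ lies within $\theta$ of an integer. This has probability at most $2\theta+2^{-p}\le3\theta$. By Markov's inequality, the probability that more than $w^2$ entries are fragile is at most $3\theta n^2/w^2\le1/(160\ell)$. Suppose that there are at most $w^2$.

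Let $Y'$ be any reading of $J$. Then $\norm{Y'-YI_J}_F^2\le4w\delta^2$. Using $h>\Gamma^{-2}/(36\sqrt{n\ell})$ and $n\le rw$, the number of entries that differ by more than $\theta h$ is at most
\[
\frac{4w\delta^2}{\theta^2h^2}\le w^2\left(\frac{72\sqrt{r\ell}\;\Gamma^2\delta}{\theta}\right)^2\le w^2 .
\]
Round $Y'$ as in \eqref{eq:freeze}. The result can differ from $KI_J$ only at these entries and at the fragile ones, hence in at most $2w^2$ places.

Subtracting its checksums from the stored ones gives the checksums of the difference. Any $4w^2$ columns of the Vandermonde matrix in \eqref{eq:check} are linearly independent modulo $q$. The difference is therefore determined modulo $q$, and the Berlekamp--Massey algorithm \cite{Massey} finds it within the stated resources. Finally, $|K|\le3/h<q/2$, so $KI_J$ is determined over the integers.
\end{proof}

\subsection{Inverting the Frozen Matrix}

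The entries of $M^{-1}$ are fractions with about $n\ell$ bits. Recovering one of them from its $2$-adic expansion would take about $n\ell$ products. Treating a $w\times w$ matrix of them as a single fraction reduces this to about $r\ell$.

\begin{lemma}\label{lem:lift}
Let $k\ge2$ be an integer. Let $M\in\ZZ^{n\times n}$ satisfy $M\equiv I\pmod2$ and $\norm{M^{-1}}\le1$, and let $R$ be an integer block. Suppose that $n$, $\norm{M}$ and $|R|$ are at most $2^k$. With probability at least $1-2^{-k}$, we can compute $M^{-1}R$ to within $2^{-k}$ in each entry. This takes $O(r^2k)$ products of $M$ with $0/1$ blocks, and $O(nwk)$ bits are kept between products. For $r=n$, the remaining work takes polynomial time and $O(nk)$ bits of space.
\end{lemma}

\begin{proof}
\emph{Masking.} Draw blocks $U_0,V_0$ with independent entries uniform in $\{0,\dots,2^{4k}-1\}$. For each part $J$, the matrix $I_J^TM^{-1}R$ is a signed sum of the four matrices
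\[
F=U^TM^{-1}V,\qquad U\in\{U_0,\,U_0+I_J\},\quad V\in\{V_0,\,V_0+R\}.
\]
It suffices to compute each such $F$ to within $2^{-k-2}$ in each entry. Note that
\[
\norm{F}\le\norm{U}\norm{V}\le(n2^{4k+1})^2\le2^{11k}.
\]

Apply Lemma~\ref{lem:denom} of the Appendix to $(M,V)$ for the two choices of $V$, and to $(M^T,U)$ for the at most $r+1$ choices of $U$. All applications succeed except with probability $(r+3)2^{-3k}\le2^{-k}$. We obtain nonsingular $D,D'\in\ZZ^{w\times w}$, with columns of length at most $2^{(r+6)k}$, such that $M^{-1}VD$ and $M^{-T}UD'$ are integer matrices. Put $b=(r+17)k$. Then
\begin{equation}\label{eq:small}
D,\quad D',\quad FD,\quad D'^TF\qquad\text{are integer matrices with entries at most }2^b .
\end{equation}
The algorithm does not know $D$ or $D'$.

\emph{Lifting.} Let $T=2b+k+2$ and $E_0=V$. For $0\le t<T$, compute
\[
X_t=E_t\bmod2,\qquad E_{t+1}=(E_t-MX_t)/2 .
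\]
The block $E_{t+1}$ is integral because $M\equiv I\pmod2$. By induction, $|E_t|\le\max\{|V|,n\norm{M}\}$. We keep only the current $E_t$ and the running sum for $F_T=\sum_{t<T}2^tU^TX_t$. These take $O(nwk+w^2T)=O(nwk)$ bits. Since $V=M\sum_{t<T}2^tX_t+2^TE_T$,
\begin{equation}\label{eq:padic}
F=F_T+2^T\,U^TM^{-1}E_T .
\end{equation}
The determinant of $M$ is odd. Thus $F\equiv F_T\pmod{2^T}$ in the ring of rationals with odd denominator.

\emph{Decoding.} Search for $P,W\in\ZZ^{w\times w}$ such that
\begin{equation}\label{eq:decode}
|P|,|W|\le2^b,\qquad\det W\ne0,\qquad F_TW\equiv P\pmod{2^T}.
\end{equation}
By \eqref{eq:small} and \eqref{eq:padic}, the pair $(P,W)=(FD,D)$ is a solution. For any solution,
\[
(D'^TF)W\equiv D'^TF_TW\equiv D'^TP\pmod{2^T}.
\]
The two outer expressions are integer matrices with entries at most $w4^b<2^{T-1}$, so they are equal. As $D'$ is nonsingular, $F=PW^{-1}$. We round this matrix and keep the result.

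There are at most $4r$ matrices $F$, and each takes $T=O(rk)$ products. For $r=n$ we have $w=1$. Then \eqref{eq:decode} is ordinary rational reconstruction of an $O(nk)$-bit number, which the extended Euclidean algorithm performs in polynomial time and linear space \cite[Section~5.10]{GG}.
\end{proof}

\section{Convergence: General Theory}\label{sec:proof}

Call a batch \emph{good} if $\norm{\Sigma^{-1/2}\hat\Sigma\Sigma^{-1/2}-I}\le\delta/8$. Since $\Sigma\preceq H_j$, a good batch satisfies
\begin{equation}\label{eq:good}
\norm{(\hat\Sigma-\Sigma)X}_{H_j^{-1}}\le\tfrac\delta8\norm{X}_{H_j}\qquad\text{for all $j$ and all blocks $X$}.
\end{equation}
Call a run \emph{regular} up to a given moment if all batches so far were good and no application of Lemma~\ref{lem:freeze} or Lemma~\ref{lem:lift} has failed.

\subsection{Accuracy of the Recursion}

\begin{lemma}\label{lem:acc}
As long as the run is regular, every call to $\Crude_j$ has accuracy $1/3$ and every call to $\Solve_j$ has accuracy $\delta$.
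\end{lemma}

\begin{proof}
We use induction on $j$. Since $I\preceq H_0\preceq2I$, the map $R\mapsto\frac23R$ has accuracy $1/3$. Its rounding error is charged to the step \eqref{eq:refine} that calls it.

\emph{From $\Crude_j$ to $\Solve_j$.} Write $H=H_j$, $X^*=H^{-1}R$, $\beta=\norm{R}_{H^{-1}}$ and $e=\norm{X-X^*}_H$. The argument of $\Crude_j$ in \eqref{eq:refine} is $H(X^*-X)+\Xi$, where $\norm{\Xi}_{H^{-1}}\le\frac\delta8(\beta+e)$ by \eqref{eq:good}. The new error is therefore at most
\[
\tfrac13\big(e+\norm{\Xi}_{H^{-1}}\big)+\norm{\Xi}_{H^{-1}}+\delta^2\beta\le\tfrac12e+\tfrac14\delta\beta .
\]
Initially $e=\beta$. After $\lceil\log(2/\delta)\rceil$ steps, $e\le\delta\beta$.

\emph{From $\Solve_j$ to the frozen matrix.} We have $H_j\succeq\lambda_jI$ and $\norm{I_J}_{H_j^{-1}}\le\lambda_j^{-1/2}$. So the block $I_J-\gamma_j\Solve_j(I_J)$ lies within
\[
\gamma_j\lambda_j^{-1}\delta+\delta^2=(1-\Gamma^{-1})\delta+\delta^2\le\delta
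\]
of $G_jI_J$, and it is a reading. Lemma~\ref{lem:freeze} then makes all products with $M_j$ exact. Together with \eqref{eq:G}, it also gives
\[
\norm{\tilde G_j-G_j}\le\Gamma^{-2},\qquad\norm{\tilde G_j^{-1}}\le2\Gamma,\qquad\norm{M_j}\le4/h,\qquad\norm{M_j^{-1}}\le h\Gamma\le1 .
\]
Hence Lemma~\ref{lem:lift} applies with $k=2p$ to the integer block $2^pY_1$. It yields $\tilde G_j^{-1}Y_1$ to working precision.

\emph{From the frozen matrix to $\Crude_{j+1}$.} Now let $X^*=H_{j+1}^{-1}R$ and $\beta=\norm{R}_{H_{j+1}^{-1}}$. Then
\[
G_jX^*=H_j^{-1}R,\qquad H_jX^*=R+\gamma_jX^*,\qquad\norm{X^*}_{H_j}\le\sqrt\Gamma\,\beta,\qquad\norm{R}_{H_j^{-1}}\le\beta .
\]
The first call in \eqref{eq:crude} gives $\norm{Y_1-G_jX^*}\le\lambda_j^{-1/2}\delta\beta$. Also $\norm{X^*}\le\lambda_j^{-1/2}\sqrt\Gamma\,\beta$. Since $\Gamma\ge2^{10}$,
\[
\lambda_j^{1/2}\norm{Y_2-X^*}\le2\Gamma\lambda_j^{1/2}\norm{Y_1-\tilde G_jX^*}+\delta^2\beta
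\le\big(2\Gamma\delta+2\Gamma^{-1/2}+\delta^2\big)\beta\le\tfrac18\beta .
\]
The argument of the last call is $H_jX^*+\gamma_j(Y_2-X^*)$, and
\[
\norm{\gamma_j(Y_2-X^*)}_{H_j^{-1}}\le\lambda_j^{1/2}\norm{Y_2-X^*}\le\tfrac18\beta .
\]
Consequently,
\[
\norm{X-X^*}_{H_{j+1}}\le\norm{X-X^*}_{H_j}\le\tfrac18\beta+\delta\big(\sqrt\Gamma+\tfrac18\big)\beta+\delta^2\beta\le\tfrac13\beta .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\paragraph{Number of batches.} Let $Q_j$ bound the number of batches used by one call to $\Solve_j$. As $\log(1/\delta)=O(\ell)$, we have $Q_0=O(\ell)$. A call to $\Crude_{j+1}$ makes two direct calls to $\Solve_j$. It also makes $O(r^2\ell)$ products with $M_j$, each needing at most $r$ further calls. Hence $Q_{j+1}=O(r^3\ell^2)\,Q_j$.

The records take at most $r$ calls per level, and \eqref{eq:outer} takes $\ell$ calls and $\ell$ batches. The whole run therefore uses at most
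\[
Q=(Lr+\ell)(Q_L+1)=(r\ell)^{O(L)}
\]
batches. This number does not depend on the batch size, which we now fix as $N=\lceil2560\,\nu Q/\delta^2\rceil$.

\paragraph{Number of samples.} The total is
\[
QN+O(N'+\ell)=\nu\,\Gamma^4(r\ell)^{O(L)}+O(\sigma^2/\eps^2).
\]
By \eqref{eq:params} and \eqref{eq:L}, both $\log\Gamma$ and $L\log(r\ell)$ are $O\big(\log(r\ell)+\sqrt{\log\kappa\,\log(r\ell)}\big)$. This gives the stated bound.

The same estimates give $\log Q+\log N=O(\ell\log c)$, where the dependence on the constant $c$ of Section~\ref{sec:arith} is now explicit. For large $c$, all counters thus fit in $p=c\ell$ bits and $Q\le2^p$.

\paragraph{Regularity.} We bound the probability of the first failure, according to its type.
\begin{itemize}
\item By Assumption~\ref{ass}(ii) and Markov's inequality, a batch fails to be good with probability at most $64\nu/(N\delta^2)\le1/(40Q)$. All batches together contribute at most $1/40$.
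\item The procedure $\Solve_j$ uses only the records of levels below $j$. Its outputs are thus independent of the shifts of level $j$, and Lemma~\ref{lem:freeze} applies. The records contribute at most $L/(80\ell)\le1/40$.
\item Each application of Lemma~\ref{lem:lift} draws new masks and uses at least one batch. These applications contribute at most $Q2^{-2p}\le1/40$.
\end{itemize}
So the run is regular throughout with probability at least $37/40$.

\paragraph{Error.} Suppose that the run is regular, and let $H=H_L$. Since $\lambda_L\le1/(8\kappa)$, we have $\lambda_LH^{-1}\preceq\frac19I$. Consider the step of \eqref{eq:outer} that is followed by $i$ further steps. Put
\[
e=\norm{x-x^*}_H,\qquad s_i=\norm{\hat z-\hat\Sigma x^*}_{\Sigma^{-1}} .
\]
By \eqref{eq:good},
\[
\norm{\hat z-\hat\Sigma x-H(x^*-x)}_{H^{-1}}\le\big(\tfrac19+\tfrac\delta8\big)e+s_i\le\tfrac18e+s_i .
\]
By Lemma~\ref{lem:acc}, the new error is at most
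\[
\tfrac18e+s_i+\delta\big(\tfrac98e+s_i\big)+\tfrac\eps{10}\le\tfrac14e+2s_i+\tfrac\eps{10} .
\]
The initial error is at most $\sqrt2$, and $4^{-\ell}\le\eps/16$. The final error is therefore at most
\[
\tfrac\eps4+2\sum_{i=0}^{\ell-1}4^{-i}s_i .
\]
If $\sigma=0$, the sum vanishes. Otherwise $\E{s_i}\le2^{i/2}\sigma/\sqrt{N'}$, because $z-Zx^*$ has mean zero. The second term then has expectation at most $4\sigma/\sqrt{N'}=\eps/80$. It exceeds $\eps/2$ with probability at most $1/40$. Outside this event all iterates have norm $2^{O(\ell)}$, as Section~\ref{sec:arith} requires. Thus $\norm{x-x^*}_\Sigma\le\norm{x-x^*}_H\le\eps$ with probability at least $9/10$.

\paragraph{Memory and time.} The $L$ records take $O(Lnw\ell)$ bits. At any moment, each level has at most one active call of each procedure. Together these calls hold $O(1)$ blocks and the state of Lemma~\ref{lem:lift}, which is $O(nw\ell)$ bits per level. By \eqref{eq:L} and $w\le2n/r$, the total is $O(n^2\ell^{3/2}/r)$. For $r=n$, the time and space claims follow from Lemmas~\ref{lem:freeze} and~\ref{lem:lift}. \qed

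\section{Conclusion}

The polynomial dependence on the condition number in the rates of randomized Kaczmarz and sketch-and-project methods is not forced by their small memory or by their one-pass access to random equations. A preconditioner need not be stored in order to be used. A short record lets it be recovered exactly from the stream, one band of the spectrum at a time.

Three questions remain open. The first is whether a factor like $2^{\sqrt{\log\kappa}}$ is necessary with subquadratic memory, or whether polylogarithmic dependence is possible. The second is whether \eqref{eq:decode} can be solved or avoided in polynomial time for every $r$. The third concerns the regime in which $r$ is a large power of $\kappa$. There Theorem~\ref{thm:main} does not improve on acceleration, and the accelerated rate may be optimal.

\appendix
\section{A Bound on the Denominator of a Random Block}

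We use the transference theorem of Banaszczyk \cite{Ban}. It states that if $\Lambda\subset\R^w$ is a full-rank lattice, and every nonzero vector of its dual lattice has length at least $\theta$, then $\Lambda$ contains $w$ linearly independent vectors of length at most $w/\theta$.

\begin{lemma}\label{lem:denom}
Let $k\ge2$, and let $M\in\ZZ^{n\times n}$ be nonsingular with $n,\norm{M}\le2^k$. Let $V$ be a fixed integer block plus a block of independent entries uniform in $\{0,\dots,2^{4k}-1\}$. With probability at least $1-2^{-3k}$, there is a nonsingular $D\in\ZZ^{w\times w}$, with columns of length at most $2^{(r+6)k}$, such that $M^{-1}VD$ is an integer matrix.
\end{lemma}

\begin{proof}
Let $d=|\det M|\le2^{nk}$. This is the order of the group $\mathcal G=\ZZ^n/M\ZZ^n$.

We first compare the columns of $V$ with uniform elements of $\mathcal G$. Each column is uniform on the $2^{4kn}$ integer points of a cube. Fix a coset of $M\ZZ^n$, and attach the cell $v+M[0,1)^n$ to each point $v$ of the coset in this cube. The cells are disjoint, have volume $d$, and lie in a cube of side $2^{4k}+2n\norm{M}$. The coset therefore has probability at most
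\[
\frac1d\left(1+\frac{2n\norm{M}}{2^{4k}}\right)^n\le\frac2d .
\]
Hence any event concerning the $w$ columns modulo $M\ZZ^n$ has probability at most $2^w$ times its probability for independent uniform elements of $\mathcal G$.

Consider the lattice and its dual
\[
\Lambda=\{y\in\ZZ^w:M^{-1}Vy\in\ZZ^n\},\qquad\Lambda^*=\ZZ^w+V^TM^{-T}\ZZ^n,
\]
and let $\theta=2^{-(r+3)k}/6$. Suppose that $\Lambda^*$ has a nonzero vector of length at most $\theta$. Then, for some $g\in M^{-T}\ZZ^n$, every coordinate of $V^Tg$ lies within $\theta$ of an integer, and some coordinate is not an integer. This event depends only on the class of $g$ modulo $\ZZ^n$, and there are $d$ such classes.

Fix $g$. The map $v\mapsto v^Tg\bmod1$ is a homomorphism from $\mathcal G$ onto $\frac1f\ZZ/\ZZ$ for some integer $f\ge1$. If $f\theta<1$, the event is impossible. Otherwise, a uniform element of $\mathcal G$ maps to within $\theta$ of an integer with probability at most $(2\theta f+1)/f\le3\theta$. Since $n\le rw$, a union bound shows that $\Lambda^*$ has a nonzero vector of length at most $\theta$ with probability at most
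\[
d\,(6\theta)^w\le2^{nk-(r+3)kw}\le2^{-3k}.
\]
Outside this event, the transference theorem gives $w$ linearly independent vectors of $\Lambda$ of length at most $w/\theta\le2^{(r+6)k}$. Take them as the columns of $D$.
\end{proof}

\end{document}
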